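\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[top=25mm, left=30mm, right=30mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bK}{\mathbf{K}}

\begin{document}

\title{\textbf{Critical zeros of Rankin--Selberg $L$-functions of arbitrary degree}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\allowdisplaybreaks
\maketitle

\begin{abstract}
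Let $\pi$ be any cuspidal automorphic representation of $\GL_n$, $n\ge2$, over a number field, and let $m\ge\max\{2,n-1\}$. We prove that, on harmonic average over cuspidal representations $\sigma$ of $\GL_m$ whose conductor is a large prime times a bounded factor, a positive proportion of the zeros of $L(s,\pi\times\sigma)$ of bounded height lie on the critical line. The proof is unconditional, and in particular the Ramanujan conjecture is not assumed. Conrey, Iwaniec and Soundararajan obtained results of this type for $n\le3$, using twists by Dirichlet characters.
\end{abstract}

\section{Introduction}

Let $F$ be a number field with ring of adeles $\A$, and let $\pi$ and $\sigma$ be unitary cuspidal automorphic representations of $\GL_n(\A)$ and $\GL_m(\A)$. We write $\Lambda(s,\pi\times\sigma)$ for the product of the local Rankin--Selberg factors over all places. Unless $\sigma\cong\tilde\pi\otimes|\det|^{it}$ for some real $t$, this function is entire and bounded in vertical strips. It satisfies
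\begin{equation}\label{FE}
\Lambda(s,\pi\times\sigma)=\varepsilon\,C^{1/2-s}\Lambda(1-s,\tilde\pi\times\tilde\sigma),
\end{equation}
where $|\varepsilon|=1$ and $C\ge1$ is the conductor (see \cite{Cog}). Let $N(T,\sigma)$ be the number of its zeros with $|\Im s|\le T$, counted with multiplicity. Let $N_0(T,\sigma)$ be the number of distinct zeros among these which lie on $\Re s=1/2$ and have odd order. The Generalized Riemann Hypothesis places every zero on this line, and a basic problem is to prove this for a positive proportion of the zeros.

For the Riemann zeta-function the problem was solved by Selberg \cite{Se}. Levinson \cite{Le} reached the proportion $1/3$, Conrey \cite{Con} reached $2/5$, and recently $2/3$ was obtained in \cite{AF}. Hafner \cite{Ha} extended Selberg's theorem to cusp forms on $\GL_2$ over $\mathbb Q$, and explicit proportions in this case are due to Bernard \cite{Be} and to Andersen and Thorner \cite{AT}. No such theorem is known for an individual cusp form on $\GL_n$ with $n\ge3$.

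One can go further by averaging over twists of $\pi$. For $F=\mathbb Q$, Conrey, Iwaniec and Soundararajan \cite{CIS} considered $L(s,\pi\times\chi)$, where $\chi$ runs over the primitive characters of conductor about $Q$. For zeros of height up to a power of $\log Q$ they obtained the proportions $14/25$, $7/20$ and $1/200$ for $n=1,2$ and $3$ respectively. The cases $n=2,3$ were studied further by Conrey, Kwan, Lin and Turnage-Butterbaugh \cite{CKLT}. This approach stops at $n=3$. The family has about $Q^2$ members and the approximate functional equation has length $Q^{n/2}$, so for $n\ge4$ the large sieve leaves no room for a mollifier. To our knowledge, a positive proportion of critical zeros has not been established for any family of twists of a cusp form on $\GL_n$ with $n\ge4$.

In this paper we obtain such a result for every $\pi$, by twisting with cusp forms of higher rank. Fix $\pi$ and an integer $m$, where
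\[
n\ge2,\qquad m\ge\max\{2,n-1\}.
\]
Put $G=\GL_m$ and $e=(0,\dots,0,1)$, and let $U$ be the group of upper triangular unipotent matrices. Fix a non-trivial character $\psi$ of $F\backslash\A$ and put $\psi(u)=\psi(\sum u_{i,i+1})$ for $u\in U(\A)$. We embed $\R_+$ in the centre, diagonally at the archimedean places, and identify $G(\A)/\R_+$ with $G^1=\{g:|\det g|=1\}$.

Let $S$ be a finite set of places containing the archimedean places and those where $\pi$ or $\psi$ is ramified. We fix a non-zero smooth function $f$ on $G(F_S)$ with the following properties.
\begin{itemize}
\item[(i)] $f(zug)=\overline{\psi}(u)f(g)$ for $z\in\R_+$, $u\in U(F_S)$, and $f$ has compact support modulo $\R_+U(F_S)$.
\item[(ii)] $f(-g)=-f(g)$.
\item[(iii)] $f=f_{v_0}\otimes f'$ for some finite place $v_0\in S$, where $f_{v_0}$ is the restriction to $|\det g|_{v_0}=1$ of a Whittaker function of a supercuspidal representation.
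\end{itemize}
Such functions exist as soon as $S$ contains a finite place. Condition (iii) serves only to remove the Eisenstein spectrum, as in \cite{JN1}.

Let $\fq\notin S$ be a prime ideal of norm $q$. For $\fp\notin S\cup\{\fq\}$ put $\bK_\fp=G(\mathcal O_\fp)$, and put $\bK_\fq=\{k\in G(\mathcal O_\fq):ek\equiv e\ (\mathrm{mod}\ \fq)\}$. For $\fp\notin S$ let $\phi_{\fp,0}$ be the function supported on $U(F_\fp)\bK_\fp$ with $\phi_{\fp,0}(uk)=\overline\psi(u)$, and set $\Phi_1=f\otimes\bigotimes_{\fp\notin S}\phi_{\fp,0}$. For a cuspidal representation $\sigma$ of $G(\A)/\R_+$ define
\begin{equation}\label{weight}
w(\sigma)=\frac1{\|\Phi_1\|^2}\sum_{\varphi}\left|\int_{U(\A)\backslash G^1}\Phi_1(g)W_\varphi(g)\,dg\right|^2.
\end{equation}
Here $\varphi$ runs over an orthonormal basis of $\sigma$, $W_\varphi$ is its $\psi$-Whittaker coefficient, and the norm is that of $L^2(U(\A)\backslash G^1)$. These are the harmonic weights of the Kuznetsov formula for $\Gamma_1(\fq)$.

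Let $\cF=\cF(\fq)$ be the set of $\sigma$ with $w(\sigma)>0$. Each $\sigma\in\cF$ is unramified outside $S\cup\{\fq\}$ and has bounded conductor at the finite places of $S$. By (ii), the central character of $\sigma_\fq$ is odd. Since $\sigma_\fq$ has a $\bK_\fq$-fixed vector, its conductor is exactly $\fq$. Hence $\Lambda(s,\pi\times\sigma)$ is entire, and $C=C_Sq^n$ with $1\le C_S\ll1$. Put
\[
\cN(T,\fq)=\sum_{\sigma\in\cF}w(\sigma)N(T,\sigma),\qquad
\cN_0(T,\fq)=\sum_{\sigma\in\cF}w(\sigma)N_0(T,\sigma).
\]
Our main result is the following.

\begin{thm}\label{main}
There is a constant $\kappa>0$, depending only on $m$ and $F$, such that
\[
\cN_0(T,\fq)\ge\kappa\,\cN(T,\fq)\qquad\text{and}\qquad\cN_0(T,\fq)\ge\kappa\,T\log q
\]
whenever $T\ge1$ and $q$ is sufficiently large in terms of $\pi$, $f$ and $T$.
\end{thm}

We deduce it from a statement on the scale of the mean spacing of the zeros.

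\begin{thm}\label{gaps}
Let $I$ be a bounded interval and $H\ge1$. Let $I_H(\sigma)$ be the set of $t\in I$ for which $\Lambda(s,\pi\times\sigma)$ has no zero $1/2+i\gamma$ of odd order with $\gamma$ real and $|\gamma-t|\le H/\log q$. Then
\[
\limsup_{q\to\infty}\sum_{\sigma\in\cF}w(\sigma)\,\mathrm{meas}\,I_H(\sigma)\ll H^{-1/6}|I|,
\]
where the implied constant depends only on $m$ and $F$.
\end{thm}

By Markov's inequality it follows that, apart from a set of $\sigma$ of weight at most $\epsilon$, every $L(s,\pi\times\sigma)$ has $\gg_\epsilon|I|\log q$ zeros on the segment $1/2+iI$. We make no attempt to compute $\kappa$, and we do not show that the zeros are simple. The problem for Dirichlet twists with $n\ge4$ remains open.

The arithmetic input is a mean square formula. Ideals are always prime to $S$, and $|\fa|$ denotes the norm of $\fa$. For $\fp\notin S$ let $\alpha_\fp$ and $\beta_\fp$ be the tuples of parameters of $L(s,\pi_\fp)$ and $L(s,\sigma_\fp)$, where $\beta_\fq$ has $m-1$ entries. Then $\Lambda(s,\pi\times\sigma)=L_S(s)L^S(s)$, where $L_S$ is the product of the factors at $S$ and
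\[
L^S(s)=\prod_{\fp\notin S}L_\fp(s)=\sum_\fa\frac{\lambda(\fa)}{|\fa|^s},\qquad
L_\fp(s)=\prod_{i,j}\left(1-\frac{\alpha_{\fp,i}\beta_{\fp,j}}{|\fp|^s}\right)^{-1}.
\]
By a \emph{symbol} we mean a Laurent polynomial in finitely many of the $\beta_\fp$ which is symmetric in the entries of each $\beta_\fp$ and is a polynomial in $\beta_\fq$. For example, $\lambda(\fa)$ is a symbol. A symbol can be evaluated at $\sigma\in\cF$. It can also be regarded as a random variable, by taking the $\beta_\fp$ to be the eigenvalues of independent Haar distributed unitary matrices, of size $m$ for $\fp\ne\fq$ and of size $m-1$ for $\fp=\fq$. We write $\E$ for the expectation in this model.

Put $\eta=1/(100m)$. We call a symbol \emph{short} if it has the form $\Xi_1(\beta)\Xi_2(\beta^{-1})$, where each $\Xi_i$ is a polynomial symbol bounded by $1$ on the unit torus, and is homogeneous of degree $\mathrm{ord}_\fp\fb_i$ in every $\beta_\fp$ for some ideal with $|\fb_i|\le q^\eta$. Finally, put $\|V\|_j=\max_{i\le j}\sup|V^{(i)}|$.

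\begin{thm}\label{mean}
Let $\Xi$ be a short symbol, let $1\le X\le q^{n/2+1/4}$, and let $V$ be a smooth function supported in $[-1,1]$. Put
\[
A=\Xi\sum_\fa\frac{\lambda(\fa)}{|\fa|^{1/2}}V\left(\log\frac{|\fa|}X\right),
\]
and define $A'$ in the same way from $\Xi',X',V'$. Then
\begin{equation}\label{meaneq}
\sum_{\sigma\in\cF}w(\sigma)A(\sigma)\overline{A'(\sigma)}=\E\big[A\overline{A'}\big]+O\big(q^{-1/12}\|V\|_j\|V'\|_j\big),
\end{equation}
where $j$ and the implied constant depend only on $\pi$ and $f$. In particular $\sum_\sigma w(\sigma)=1+O(q^{-1/12})$.
\end{thm}

The point is that $X$ may exceed the square root of the conductor by a power of $q$. Second moments of Rankin--Selberg $L$-functions of high rank were studied through period integrals and Parseval's identity by Blomer \cite{Bl} and Jana \cite{Ja}, and through relative trace formulas by Yang \cite{Y} and Jana and Nunes \cite{JN2}. Our proof of Theorem \ref{mean} also rests on Parseval's identity, and the smallness of the off-diagonal terms at large level is related to the stability observed in \cite{Y}. The zeros are detected by the method of Hardy, Littlewood and Selberg. The mollifier is Selberg's inverse square root, restricted to small primes in the spirit of Radziwi\l\l{} and Soundararajan \cite{RS}. Sections 2--4 deduce Theorems \ref{main} and \ref{gaps} from Theorem \ref{mean}, which is proved independently in Section 5.

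\section{Detecting zeros on the critical line}

In this section we derive an inequality which must hold wherever Hardy's function keeps its sign. Throughout we put $L=\log q$. We often use the bounds $|\alpha_{\fp,i}|,|\beta_{\fp,j}|<|\fp|^{1/2}$ of Jacquet and Shalika.

We first control the places in $S$. Let $\|\sigma_\infty\|$ be the norm of the infinitesimal character of $\sigma$. If $\mathcal D$ lies in the centre of the universal enveloping algebra, then $\mathcal Df$ also satisfies (i)--(iii). Replacing $f$ by $\mathcal Df$ multiplies the integral in (\ref{weight}) by the eigenvalue on $\sigma$ of the transpose of $\mathcal D$. We apply the last statement of Theorem \ref{mean} to $\mathcal Df$, for $\mathcal D$ in a finite set of generators. This gives
\begin{equation}\label{tight}
\sum_{\sigma\in\cF}w(\sigma)(1+\|\sigma_\infty\|)\ll_{\pi,f}1.
\end{equation}
Let $\cF_R$ be the set of $\sigma\in\cF$ with $\|\sigma_\infty\|\le R$. Its complement has weight $O_{\pi,f}(1/R)$.

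For $\sigma\in\cF_R$, the function $L_S(s)$ is a product of boundedly many factors $\Gamma_\R(s+\mu)$ and $(1-\omega|\fp|^{-s})^{-1}$, whose parameters $\mu,\omega$ lie in a compact set independent of $\fq$. Put
\[
B(t)=\frac{e^{-t^2}C_S^{it/2}}{L_S(1/2-it,\tilde\pi\times\tilde\sigma)}.
\]
This function is entire. By Stirling's formula it is $O(e^{-(\Re t)^2/2})$ in every horizontal strip, uniformly on $\cF_R$. Hence
\begin{equation}\label{b}
B(t)=\int_\R b(x)e^{ixt}\,dx,\qquad b(x)\ll_{a,R}e^{-a|x|}\quad\text{for every }a>0.
\end{equation}

Next we define the mollifier. Let $K$ be a constant with $K^4\ge2/\eta$, and put
\[
y=q^{\eta/K},\qquad\delta=K^{-5},
\]
so that $2\delta L\le\log y$. Fix a smooth function $0\le\rho\le1$, supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Define $\nu(\fb)$ and $M(t)$ by
\[
\prod_{\substack{\fp\notin S\\|\fp|\le y}}L_\fp(s)^{-1/2}=\sum_\fb\frac{\nu(\fb)}{|\fb|^s},\qquad
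M(t)=\sum_\fb\frac{\nu(\fb)\rho_\fb}{|\fb|^{1/2+it}},\qquad\rho_\fb=\rho\left(\frac{\log|\fb|}{\eta L}\right).
\]
For real $t$ put
\begin{align*}
Y(t)&=\varepsilon^{-1/2}q^{int/2}B(t)L^S(1/2+it)|M(t)|^2\\
&=e^{-t^2}\left|\frac{M(t)}{L_S(1/2+it)}\right|^2\varepsilon^{-1/2}C^{it/2}\Lambda(1/2+it,\pi\times\sigma).
\end{align*}
By (\ref{FE}) this function is real. It changes sign only at zeros of $\Lambda$ of odd order.

The function $Y$ extends to an entire function which decays rapidly in horizontal strips. On the line $\Im t=-2$, the continuation of $L^S(1/2+it)|M(t)|^2$ is the absolutely convergent series $\sum c(\fa,\fb,\fc)e^{-it\ell}$, where
\[
c(\fa,\fb,\fc)=\frac{\lambda(\fa)\nu(\fb)\overline{\nu(\fc)}\rho_\fb\rho_\fc}{|\fa\fb\fc|^{1/2}},\qquad\ell=\log\frac{|\fa\fb|}{|\fc|}.
\]
Write $Y(t)=\int\Theta(\xi)e^{-i\xi t}d\xi$. Moving the path in the inverse transform to $\Im t=-2$, we find
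\[
\Theta(\xi)=\varepsilon^{-1/2}\sum_{\fa,\fb,\fc}c(\fa,\fb,\fc)\,b(\ell-nL/2-\xi).
\]
For a bounded function $h$ which vanishes for large positive arguments, define
\[
Y(t;h)=\int_\R h\left(\frac\xi L\right)\Theta(\xi)e^{-i\xi t}\,d\xi,\qquad
D(t;h)=\sum_{\fa,\fb,\fc}c(\fa,\fb,\fc)e^{-it\ell}\,h\left(\frac\ell L-\frac n2\right).
\]
The second sum is finite. The formula for $\Theta$ gives
\begin{equation}\label{YD}
Y(t;h)=\varepsilon^{-1/2}q^{int/2}\int_\R b(x)e^{ixt}D\big(t;h(\cdot-x/L)\big)\,dx.
\end{equation}

We need two choices of $h$. Fix a smooth function $0\le h_*\le1$ with $h_*(x)+h_*(-x)=1$ and $h_*(x)=0$ for $x\ge1/10$. Since $\Theta(-\xi)=\overline{\Theta(\xi)}$, we have
\begin{equation}\label{half}
Y(t)=2\,\Re\,Y(t;h_*).
\end{equation}
Fix also an even Schwartz function $J\ge0$ with $\int J=1$, whose transform $\hat J(x)=\int J(u)e^{-ixu}du$ is supported in $[-1,1]$. Put $J_\delta(u)=\delta L\,J(\delta Lu)$ and $h_\delta(x)=\hat J(x/\delta)$. Then
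\begin{equation}\label{avg}
\int_\R Y(t+u)J_\delta(u)\,du=Y(t;h_\delta).
\end{equation}

\begin{prop}\label{detect}
Let $\sigma\in\cF_R$ and $t\in I_H(\sigma)$. Then
\[
|B(t)|\le|Y(t;h_\delta)|+4\int_{|u|>H/L}|Y(t+u;h_*)|J_\delta(u)\,du+O_{\pi,f,K,R}(1/L).
\]
\end{prop}

\begin{proof}
Since $Y$ keeps its sign on $[t-H/L,t+H/L]$, we have
\[
\int|Y(t+u)|J_\delta(u)\,du\le\left|\int Y(t+u)J_\delta(u)\,du\right|+2\int_{|u|>H/L}|Y(t+u)|J_\delta(u)\,du.
\]
In view of (\ref{half}) and (\ref{avg}), it suffices to show that the left hand side is at least $|B(t)|-O(1/L)$.

We have $|Y(t)|=|B(t)L^S(1/2+it)M(t)^2|$. Write $L^S(1/2+it)M(t)^2=\sum d(\fa)|\fa|^{-1/2-it}$ for $\Im t=-2$. Then $d((1))=1$, $d(\fa)=0$ for $1<|\fa|\le y$, and $d(\fa)\ll|\fa|^{5/4}$ in general. Moving the path as before, we obtain
\[
\int B(t+u)L^S(\tfrac12+it+iu)M(t+u)^2J_\delta(u)\,du
=\int b(x)e^{ixt}\sum_\fa\frac{d(\fa)}{|\fa|^{1/2+it}}\hat J\left(\frac{\log|\fa|-x}{\delta L}\right)dx.
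\]
If $|x|\le\delta L$, only $\fa=(1)$ contributes, and the sum is $1+O(|x|/\delta L)$. If $|x|>\delta L$, the sum is $\ll e^{O(|x|)}$. By (\ref{b}), the integral equals $B(t)+O(1/L)$.
\end{proof}

\section{The mean square of the mollified sums}

Put $a(\fp^k)=\sum_i\alpha_{\fp,i}^k$. The function $L^S(s,\pi\times\tilde\pi)$ has a simple pole at $s=1$ and no other pole or zero on $\Re s=1$ \cite{Sh}. Hence, by the Wiener--Ikehara theorem,
\[
\Psi(x):=\sum_{|\fp|^k\le x,\ \fp\notin S}|a(\fp^k)|^2\log|\fp|\sim x.
\]
Adding a prime $\fp$ to $S$ and replacing $f$ by $f\otimes\phi_{\fp,0}$ does not change the weights. We may therefore assume from the start that
\begin{equation}\label{cheb}
\Psi(x)\le2x\qquad\text{for all }x\ge1.
\end{equation}
In Lemmas \ref{euler}--\ref{model} we work in the random model with $q$ large in terms of $K$, and the implied constants depend only on $m$ and $F$. Put
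\[
\Pi(t)=\prod_{\fp\notin S,\ |\fp|\le y}L_\fp(1/2+it).
\]
In the model, the Dirichlet series of $\Pi$, $\log\Pi$ and $\Pi^{-1/2}$ converge absolutely for real $t$.

\begin{lem}\label{euler}
For real $t$ and $\tau$ we have
\[
\E\left|\frac{\Pi(t)}{\Pi(t+\tau)}\right|^4\le(1+|\tau|\log y)^{O(1)},\qquad\E\left|\frac{\Pi'(t)}{\Pi(t)}\right|^4\ll\log^4y.
\]
\end{lem}

\begin{proof}
We have
\[
\log\Pi(t)=\sum_{|\fp|\le y}\sum_{k\ge1}\frac{a(\fp^k)\sum_j\beta_{\fp,j}^k}{k|\fp|^{k(1/2+it)}}.
\]
Thus $\log\Pi(t)-\log\Pi(t+\tau)$ is a sum over $\fp$ of independent variables of mean zero. By Cauchy's inequality, the variable at $\fp$ is bounded by a number $c_\fp$ with
\[
\sum_\fp c_\fp^2\ll\Sigma(\tau):=\sum_{|\fp|\le y}\sum_{k\ge1}\frac{|a(\fp^k)|^2}{|\fp|^k}\min\{1,\tau^2\log^2|\fp^k|\}.
\]
We claim that $\Sigma(\tau)\ll\log(1+\tau^2\log^2y)$. By the bound $|\alpha_{\fp,i}|\le|\fp|^{1/2-1/(n^2+1)}$ of Luo, Rudnick and Sarnak \cite{LRS}, the terms with $k>n^2+1$ contribute $O(\min\{1,\tau^2\})$. By (\ref{cheb}), the terms with $k\le n^2+1$ and $2^{i-1}<\log|\fp^k|\le2^i$ contribute $O(\min\{1,4^i\tau^2\})$. Summing over $1\le2^i\ll\log y$ proves the claim.

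Hoeffding's inequality states that $\E e^{v\sum X_\fp}\le\exp(v^2\sum c_\fp^2/2)$ for real $v$ and independent real variables of mean zero with $|X_\fp|\le c_\fp$. Taking $v=4$ gives the first estimate. For $\Pi'/\Pi$, the corresponding sum of squares is $\ll\lim_{\tau\to0}\Sigma(\tau)/\tau^2\ll\log^2y$. Applying the inequality to its real and imaginary parts with $v=\pm1/\log y$ gives the second estimate.
\end{proof}

Expand $Z(t)=\Pi(t)|M(t)|^2$ as $\sum_\fr Z_\fr|\fr|^{-it}$, by collecting the terms with $\fa\fb\fc^{-1}=\fr$. Here $\fr$ runs over fractional ideals composed of primes of norm at most $y$, and $Z_\fr=0$ if $|\fr|<q^{-\eta}$.

\begin{lem}\label{small}
We have
\[
\sum_\fr\E|Z_\fr|^2\ll1,\qquad\sum_\fr\E|Z_\fr|^2\log^2|\fr|\ll\log^2y.
\]
\end{lem}

\begin{proof}
The variable $Z_\fr$ is homogeneous of degree $\mathrm{ord}_\fp\fr$ in $\beta_\fp$, and the model is invariant under $\beta_\fp\mapsto e^{i\theta}\beta_\fp$. Hence the $Z_\fr$ are orthogonal, and the two sums are $\E|Z(t)|^2$ and $\E|Z'(t)|^2$. Write $\rho(v)=\int\tilde\rho(x)e^{-ixv}dx$, where $\tilde\rho$ is a Schwartz function. Then
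\[
Z(t)=\iint\tilde\rho(x)\overline{\tilde\rho(x')}\;\Pi(t)\,\Pi\Big(t+\frac x{\eta L}\Big)^{-1/2}\,\overline{\Pi\Big(t+\frac{x'}{\eta L}\Big)^{-1/2}}\,dx\,dx'.
\]
Recall that $\log y\le\eta L$. By Lemma \ref{euler} and H\"older's inequality, the product of the three Euler products has $L^4$-norm at most $(2+|x|+|x'|)^{O(1)}$. Its logarithmic derivative in $t$ has $L^4$-norm $O(\log y)$. Both estimates now follow from the inequalities of H\"older and Minkowski.
\end{proof}

We turn to the large primes. Let $\lambda_0(\fn)\ge0$ be the coefficients of $L^S(s,\pi\times\tilde\pi)$. Let $\mathcal R$ be the set of ideals of norm at most $q^n$ having no prime factor of norm at most $y$.

\begin{lem}\label{rough}
For every interval $I'$ of length $2\delta L$ we have
\[
\sum_{\fn\in\mathcal R}\frac{\lambda_0(\fn)}{|\fn|}\ll K^2,\qquad
\sum_{\substack{\fn\in\mathcal R,\ \fn\ne(1)\\\log|\fn|\in I'}}\frac{\lambda_0(\fn)}{|\fn|}\ll K^3\delta.
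\]
\end{lem}

\begin{proof}
We have $\log L^S(s,\pi\times\tilde\pi)=\sum|a(\fp^k)|^2k^{-1}|\fp|^{-ks}$. By positivity and (\ref{cheb}), the first sum is at most
\[
\exp\left(\int_y^{q^n}\frac{d\Psi(x)}{x\log x}\right)\ll\left(\frac{nL}{\log y}\right)^2\ll K^2.
\]
In the second sum we have $\log|\fn|>\log y$, and
\[
\lambda_0(\fn)\log|\fn|=\sum_{\fn=\fn'\fp^k}\lambda_0(\fn')|a(\fp^k)|^2\log|\fp|.
\]
For fixed $\fn'\in\mathcal R$, the number $\log|\fp^k|$ lies in an interval of length $2\delta L$. By (\ref{cheb}), the sum of $|a(\fp^k)|^2|\fp|^{-k}\log|\fp|$ over this range is $O(\delta L)$. Hence the second sum is $\ll K^2\delta L/\log y\ll K^3\delta$.
\end{proof}

\begin{lem}\label{model}
If $h$ vanishes on $[1/5,\infty)$, then $\E|D(t;h)|^2\ll K^2\sup|h|^2$. Moreover, $\E|D(t;h_\delta)|^2\ll K^{-2}$.
\end{lem}

\begin{proof}
Separating the large prime factors of $\fa$, we have
\[
D(t;h)=\sum_{\fn\in\mathcal R}\sum_\fr\frac{\lambda(\fn)Z_\fr}{|\fn|^{1/2}|\fn\fr|^{it}}\,h\left(\frac{\log|\fn\fr|}L-\frac n2\right).
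\]
The terms are orthogonal by homogeneity, and $\lambda(\fn)$ is independent of $Z_\fr$. Cauchy's identity gives
\begin{equation}\label{cauchy}
\lambda(\fp^k)=\sum_{|\mu|=k}s_\mu(\alpha_\fp)s_\mu(\beta_\fp),\qquad\lambda_0(\fp^k)=\sum_{|\mu|=k}|s_\mu(\alpha_\fp)|^2,
\end{equation}
where $\mu$ runs over partitions and $s_\mu$ is the Schur polynomial. The non-zero $s_\mu(\beta_\fp)$ are orthonormal, so $\E|\lambda(\fn)|^2\le\lambda_0(\fn)$. Therefore
\[
\E|D(t;h)|^2\le\sum_{\fn\in\mathcal R}\sum_\fr\frac{\lambda_0(\fn)}{|\fn|}\E|Z_\fr|^2\left|h\left(\frac{\log|\fn\fr|}L-\frac n2\right)\right|^2.
\]
The first assertion follows from Lemmas \ref{small} and \ref{rough}.

Now take $h=h_\delta$, which is bounded by $1$ and supported in $[-\delta,\delta]$. For fixed $\fr$, the number $\log|\fn|$ is confined to an interval of length $2\delta L$. So the terms with $\fn\ne(1)$ contribute $O(K^3\delta)=O(K^{-2})$. If $\fn=(1)$, then $\log|\fr|\ge L/2$. By Lemma \ref{small} these terms contribute $O(\log^2y/L^2)=O(K^{-2})$.
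\end{proof}

We now return to the family. Write $\|A\|_\cF^2=\sum w(\sigma)|A(\sigma)|^2$. For $\sigma\in\cF_R$ put
\[
\Delta(t;h)=\big|Y(t;h)-\varepsilon^{-1/2}q^{int/2}B(t)D(t;h)\big|,
\]
and put $\Delta(t;h)=0$ for the other $\sigma$.

\begin{prop}\label{family}
There is a constant $c_0$, depending only on $m$ and $F$, such that for all real $t$
\[
\|D(t;h_*)\|_\cF\le c_0K+O\left(\frac{(1+|t|)^j}L\right),\qquad
\|D(t;h_\delta)\|_\cF\le\frac{c_0}K+O\left(\frac{(1+|t|)^j}L\right),
\]
and
\[
\|\Delta(t;h_*)\|_\cF+\|\Delta(t;h_\delta)\|_\cF=O\left(\frac{(1+|t|)^j}L\right).
\]
Here the $O$-constants may depend on $\pi$, $f$, $K$ and $R$.
\end{prop}

\begin{proof}
Let $h$ be smooth and vanish on $[1/5,\infty)$. In $D(t;h)$ we have $|\fa|\le q^{n/2+1/5+\eta}$. For $\fp\ne\fq$, unitarity shows that the entries of $\overline{\beta_\fp}$ are a permutation of those of $\beta_\fp^{-1}$. Thus $\overline{\nu(\fc)}$ is the same polynomial in $\beta^{-1}$ on $\cF$ and in the model. On the unit torus, $\nu(\fb)|\fb|^{-1/2}$ is bounded by the $mn$-fold divisor function.

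We split the sum over $\fa$ by a smooth partition of unity in $\log|\fa|$. Then $D(t;h)$ becomes a linear combination, with coefficients $O(q^\epsilon)$, of $O(q^{2\eta}L)$ symbols of the type in Theorem \ref{mean}. Each has $\|V\|_j\ll(1+|t|)^j\|h\|_j$. Since $4\eta\le1/50$, that theorem gives
\begin{equation}\label{transfer}
\|D(t;h)\|_\cF^2=\E|D(t;h)|^2+O\big(q^{-1/20}(1+|t|)^{2j}\|h\|_j^2\big).
\end{equation}
The first two estimates follow from Lemma \ref{model}.

Let $h$ be $h_*$ or $h_\delta$, and put $h_x=h(\cdot-x/L)-h$. By (\ref{b}) and (\ref{YD}),
\[
\Delta(t;h)\ll\int e^{-a|x|}|D(t;h_x)|\,dx
\]
for every fixed $a$. If $|x|\le L/10$, then $h_x$ vanishes on $[1/5,\infty)$ and $\|h_x\|_j\ll|x|/L$. By (\ref{transfer}) and Lemma \ref{model}, we then have $\|D(t;h_x)\|_\cF\ll(1+|t|)^j|x|/L$. If $|x|>L/10$, we use the trivial bound $D(t;h_x)\ll e^{O(|x|)}$. Minkowski's inequality, with $a$ large, completes the proof.
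\end{proof}

\section{Completing the proofs of Theorems \ref{main} and \ref{gaps}}

We begin with Theorem \ref{gaps}. We may assume that $H$ is large in terms of $m$. Take $K=H^{1/6}$, so that $\delta H=K$. Fix $R$ and $\vartheta>0$. For $t\in I$, let $\mathcal E(t)$ be the set of $\sigma\in\cF_R$ with $t\in I_H(\sigma)$ and $|B(t)|\ge\vartheta$. For such $\sigma$ we have $|B(t+u)/B(t)|\le1+O(|u|)$ by (\ref{b}). Dividing the inequality of Proposition \ref{detect} by $|B(t)|$, we obtain
\begin{align*}
1-O(1/L)\le{}&|D(t;h_\delta)|+\vartheta^{-1}\Delta(t;h_\delta)\\
&+4\int_{|u|>H/L}\Big\{(1+O(|u|))|D(t+u;h_*)|+\vartheta^{-1}\Delta(t+u;h_*)\Big\}J_\delta(u)\,du,
\end{align*}
where the $O$-constants are independent of $\sigma$, $t$ and $\fq$.

We multiply by $w(\sigma)$, sum over $\mathcal E(t)$, and apply Cauchy's inequality and Proposition \ref{family}. Since $\int|u|^iJ_\delta(u)du=o(1)$ for each $i\ge1$, we find
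\begin{equation}\label{exc}
\sum_{\sigma\in\mathcal E(t)}w(\sigma)\le\frac{c_0}K+4c_0K\int_{|v|>K}J(v)\,dv+o(1)\le\frac{c_1}K+o(1)
\end{equation}
uniformly for $t\in I$. Here $c_1$ depends only on $m$ and $F$.

It remains to remove the two auxiliary conditions. On the real line, $|B(t)|=e^{-t^2}|L_S(1/2+it)|^{-1}$. For $\sigma\in\cF_R$, the functions $1/L_S$ belong to a family of non-zero entire functions which is continuously parametrized by a compact set independent of $\fq$. Hence the measure of $\{t\in I:|B(t)|<\vartheta\}$ tends to $0$ with $\vartheta$, uniformly in $\sigma\in\cF_R$ and $\fq$. We integrate (\ref{exc}) over $I$, and let $q\to\infty$, $\vartheta\to0$ and $R\to\infty$ in this order. In view of (\ref{tight}), this proves Theorem \ref{gaps}.

For Theorem \ref{main}, take $I=[-T/2,T/2]$. Choose $H$, depending only on $m$ and $F$, so that the bound in Theorem \ref{gaps} is at most $T/4$. Each point of $I\setminus I_H(\sigma)$ lies within $H/L$ of the ordinate of a zero counted by $N_0(T,\sigma)$. Therefore, for large $q$,
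\begin{equation}\label{lower}
\cN_0(T,\fq)\ge\frac L{2H}\sum_\sigma w(\sigma)\big(T-\mathrm{meas}\,I_H(\sigma)\big)\ge\frac{TL}{4H}.
\end{equation}
On the other hand, the logarithmic derivative of the Hadamard product on $\Re s=3$ gives the standard bound
\[
N(T,\sigma)\ll_{m,F}T\Big(\log C+\log\big(2+T+\|\pi_\infty\|+\|\sigma_\infty\|\big)\Big).
\]
By (\ref{tight}), it follows that $\cN(T,\fq)\ll_{m,F}TL$ for large $q$. Together with (\ref{lower}), this proves Theorem \ref{main}.

\section{Appendix. Proof of the mean square formula (\ref{meaneq})}

In this section the implied constants may depend on $\pi$ and $f$. We normalize the measures so that $U(F)\backslash U(\A)$ and the groups $G(\mathcal O_\fp)$, $U(\mathcal O_\fp)$ for $\fp\notin S$ have volume $1$. Then $\|\Phi_1\|^2\asymp q^{-m}$. For an adelic row vector $x$ put $\|x\|_v=\max_i|x_i|_v$ and $\|x\|=\prod_v\|x\|_v$. Let $P\subset G$ be the stabilizer of $e$. We write $U_n$ and $P_n$ for the corresponding subgroups of $\GL_n$, and $\delta_m$ for the modular character of the Borel subgroup of $G$. Smaller general linear groups are embedded in the upper left corner.

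We use three known results.

\begin{itemize}
\item[(a)] \emph{Whittaker functions of newvectors} (Shintani \cite{Shi}, Miyauchi \cite[Theorem 4.1]{Mi}). Let $W$ be the newvector of a generic representation of $G(F_\fp)$, $\fp\notin S$, whose $L$-factor has parameters $\beta$. Let $\varpi$ be a uniformizer and $\mu\in\mathbb Z^m$, with $\mu_m=0$ if the representation is ramified. Then $W(\varpi^\mu)=\delta_m^{1/2}(\varpi^\mu)s_\mu(\beta)W(1)$ if $\mu_1\ge\dots\ge\mu_m$, and $W(\varpi^\mu)=0$ otherwise.

\item[(b)] \emph{The Kirillov model} (Gelfand and Kazhdan, see \cite{BZ}; Jacquet \cite[Proposition 5]{J}; Kemarsky \cite[Theorem 1]{Ke}). Every smooth function on $P_n(F_S)$ which transforms by $\overline\psi$ under $U_n(F_S)$, and has compact support modulo this group, is the restriction of a smooth $\overline\psi$-Whittaker function of $\pi_S$. The extension depends continuously on the function.

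\item[(c)] \emph{Rapid decay} (see \cite[I.2]{MW}). A smooth vector $\varphi\in\pi$ is bounded. For every $a>0$ and every non-zero $x\in F^n$ we have
\[
\varphi(g)\ll_a\big(\|xg\|\,|\det g|^{-1/n}\big)^a.
\]
At a fixed level, both bounds are controlled by continuous seminorms of $\varphi$. This is the usual decay on a Siegel set, where $\|xg\|$ is bounded below by a constant times the absolute value of the last diagonal entry of $g$.
\end{itemize}

We denote by $W^S=\prod_{\fp\notin S}W_\fp$ the normalized spherical $\overline\psi$-Whittaker function of $\pi$ outside $S$.

For $\fp\notin S$ and dominant $\mu\in\mathbb Z^m$, with $\mu_m=0$ if $\fp=\fq$, let $\phi_{\fp,\mu}$ be the function supported on $U(F_\fp)\varpi^\mu\bK_\fp$ with
\[
\phi_{\fp,\mu}(u\varpi^\mu k)=\overline\psi(u)\delta_m^{1/2}(\varpi^\mu).
\]
The products $\prod s_{\mu_\fp}(\beta_\fp)$ form an orthonormal basis of the space of symbols. We send such a product to $f\otimes\bigotimes\phi_{\fp,\mu_\fp}$ and extend linearly. This defines a map $A\mapsto\Phi_A$. By the Iwasawa decomposition and (a),
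\begin{equation}\label{iso}
\langle\Phi_A,\Phi_{A'}\rangle=\|\Phi_1\|^2\,\E\big[A\overline{A'}\big],\qquad\int\Phi_AW_\varphi=A(\sigma)\int\Phi_1W_\varphi\quad(\varphi\in\sigma).
\end{equation}
In the second formula, both integrals vanish unless $\sigma$ is unramified outside $S\cup\{\fq\}$ and $\sigma_\fq$ has conductor $\fq$.

For $\Phi=\Phi_A$, or a right translate of it, put
\[
\cG_\Phi(g)=\sum_{\gamma\in U(F)\backslash P(F)}\Phi(\gamma g),\qquad
\mathcal P_\Phi(g)=\sum_{\gamma\in P(F)\backslash G(F)}\cG_\Phi(\gamma g).
\]
The sums are locally finite, and the Poincar\'e series $\mathcal P_\Phi$ has compact support on $G(F)\backslash G^1$. It is cuspidal, because the representation generated by $f_{v_0}$ has vanishing Jacquet modules. Unfolding gives $\int\mathcal P_\Phi\varphi=\int\Phi W_\varphi$. Hence, by Parseval's identity and (\ref{iso}),
\begin{equation}\label{pars}
\sum_{\sigma\in\cF}w(\sigma)A(\sigma)\overline{A'(\sigma)}=\|\Phi_1\|^{-2}\big\langle\mathcal P_{\Phi_A},\mathcal P_{\Phi_{A'}}\big\rangle.
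\end{equation}

The off-diagonal part of this inner product is controlled by the next lemma. For an idele $\theta$, we call $\Omega=\{x\in\A^m:\|x\|_v\le|\theta|_v\text{ for all }v\}$ a \emph{box of size} $|\theta|$. Put
\[
r_\Omega(g)=\#\{x\in F^m\setminus\{0\}:xg\in\Omega\},\qquad X_0=q^{n/2+1/4}.
\]
The function $r_\Omega$ is left $G(F)$-invariant.

\begin{lem}\label{key}
Let $A$ be as in Theorem \ref{mean} with $\Xi=1$, and put $\Phi=\Phi_A$. If $\Omega$ is a box of size at most $X_0^{1/m}q^{-1+1/(8m)}$, then
\begin{equation}\label{keyeq}
\int_{P(F)\backslash G^1}|\cG_\Phi(g)|^2r_\Omega(g)\,dg\ll q^{-m-1/8}\|V\|_j^2.
\end{equation}
\end{lem}

\begin{proof}
By (\ref{cauchy}), writing $g^S$ for the part of $g$ outside $S$, we have
\begin{equation}\label{Phi}
\Phi(g)=f(g_S)\,|\det g^S|^{1/2}\,V\left(\log\frac1{X|\det g^S|}\right)\prod_{\fp\notin S}\sum_\mu s_\mu(\alpha_\fp)\phi_{\fp,\mu}(g_\fp).
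\end{equation}
Here $\mu$ runs over partitions with at most $\min\{m,n\}$ parts, and $\mu_m=0$ at $\fq$. In particular, if $g\in G^1$ and $\Phi(g)\ne0$, then
\begin{equation}\label{supp}
g=zutk,\qquad|\det t|\asymp X^{-1},\qquad|z|\asymp X^{1/m}.
\end{equation}
In this decomposition $z\in\R_+$ has idelic norm $|z|$, $u\in U(\A)$, $t=(\varpi^{\mu_\fp})_{\fp\notin S}$ with partitions $\mu_\fp$ as above, and $k\in\mathcal C\times\prod_{\fp\notin S}\bK_\fp$ for a fixed compact set $\mathcal C\subset G(F_S)$.

\medskip
\noindent\emph{The case $m=n-1$.} Here $n\ge3$. By (b), there is a Whittaker function $W_S$ of $\pi_S$ with
\[
W_S(\mathrm{diag}(g_S,1))=f(g_S)V(\log|\det g_S|).
\]
Let $\varphi\in\pi$ have Whittaker function $W=W_SW^S$. By (b) and (c), $\sup|\varphi|\ll\|V\|_j$. For $g\in G^1$ let $\tilde g\in\R_+g$ be determined by $|\det\tilde g|=1/X$, and put $\Phi^0(g)=W(\mathrm{diag}(\tilde g,1))$. We apply (a) to $\pi$ and use $\delta_n(\mathrm{diag}(t,1))=\delta_m(t)|\det t|$. Comparing with (\ref{Phi}), we see that $\Phi(g)=\Phi^0(g)$ if $eg_\fq\in e+\fq\mathcal O_\fq^m$, and that $\Phi(g)=0$ otherwise.

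The Whittaker expansion of $\varphi$ reads
\[
\varphi\left(\begin{pmatrix}1_m&x\\&1\end{pmatrix}\begin{pmatrix}\tilde g&\\&1\end{pmatrix}\right)=\sum_{\gamma\in P(F)\backslash G(F)}\overline\psi(e\gamma x)\,\cG_{\Phi^0}(\gamma g).
\]
By Parseval's identity in $x\in F^m\backslash\A^m$, we get $\sum_\gamma|\cG_{\Phi^0}(\gamma g)|^2\ll\|V\|_j^2$ for every $g$. Both $\cG_{\Phi^0}$ and $r_\Omega$ are right $G(\mathcal O_\fq)$-invariant, and the average of the congruence condition over this group is at most $(q^m-1)^{-1}$. Hence, by Siegel's mean value formula, the left hand side of (\ref{keyeq}) is
\[
\ll q^{-m}\|V\|_j^2\int_{G(F)\backslash G^1}r_\Omega(g)\,dg\ll q^{-m}\|V\|_j^2\,\mathrm{vol}(\Omega).
\]
Since $\mathrm{vol}(\Omega)\ll X_0q^{-m+1/8}=q^{11/8-n/2}\le q^{-1/8}$, this proves (\ref{keyeq}).

\medskip
\noindent\emph{The case $m\ge n$.} Let $Q=\GL_{n-1}\cdot U\subset P$ and put
\[
\mathcal H(g)=\sum_{\gamma\in U_{n-1}(F)\backslash\GL_{n-1}(F)}\Phi(\gamma g),\qquad\text{so that}\qquad\cG_\Phi(g)=\sum_{\gamma\in Q(F)\backslash P(F)}\mathcal H(\gamma g).
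\]
We claim that for every $a>0$ there is $j$ such that
\begin{equation}\label{claim}
\mathcal H(g)\ll_aq^{-a}\|V\|_j\qquad\text{whenever }g\in G^1,\ r_\Omega(g)\ne0.
\end{equation}
After replacing $g$ by some $\gamma g$, we may assume that $\Phi(g)\ne0$ and write $g$ as in (\ref{supp}). The last $m-n$ diagonal entries of $t$ are $1$. Let $g'\in\GL_n(\A)$ be the upper left block of $ut$, and put $X_1=|\det g'|^{-1}\asymp X$. Then $ut=u'g'$, where $u'$ lies in the unipotent radical of the parabolic subgroup of type $(n,1,\dots,1)$. Conjugation by $\GL_{n-1}$ preserves this radical and the value of $\psi$ on it. Hence $\Phi(\gamma g)=\overline\psi(u')\Phi(\gamma g'k)$ for $\gamma\in\GL_{n-1}(F)$.

Put $p=\gamma g'$. Its last row is integral outside $S$, and $p_S\in P_n(F_S)$. If $m=n$, then also $p_\fq\in P_n(F_\fq)$. By the Iwasawa decomposition and (a), for every $\fp\notin S$ we therefore have
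\[
\sum_\mu s_\mu(\alpha_\fp)\phi_{\fp,\mu}(p_\fp)=|\det p_\fp|^{(m-n)/2}W_\fp(p_\fp).
\]
Since $|\det p^S|^{-1}=X_1|\det p_S|$, formula (\ref{Phi}) becomes
\[
\Phi(pk)=X_1^{-(m-n+1)/2}\,\xi(p_S)\,W^S(p^S),
\]
where
\[
\xi(p_S)=|\det p_S|^{-(m-n+1)/2}\,V\left(\log\frac{X_1|\det p_S|}X\right)f(p_Sk_S).
\]
The function $\xi$ is of the type considered in (b). Uniformly in $k_S$ and $X_1$, it is supported in a fixed compact set modulo $U_n(F_S)$, it has a fixed level at the finite places, and its derivatives of order at most $j$ are $O(\|V\|_j)$. Let $W_S$ extend $\xi$, and let $\varphi\in\pi$ have Whittaker function $W_SW^S$. The sum over $\gamma$ is exactly the Whittaker expansion of $\varphi$. Thus
\begin{equation}\label{Hphi}
|\mathcal H(g)|=X_1^{-(m-n+1)/2}|\varphi(g')|\ll|\varphi(g')|.
\end{equation}

Now let $x\in F^m$ be non-zero with $xg\in\Omega$. Since $1/n\ge1/m$, $X\le X_0$ and $X_0^{1/n}\le q^{5/8}$, it follows from (\ref{supp}) that
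\begin{equation}\label{short}
\|xut\|\ll X^{-1/m}X_0^{1/m}q^{-15/16}\le X^{-1/n}X_0^{1/n}q^{-15/16}\le X^{-1/n}q^{-5/16}.
\end{equation}
Let $x'\in F^n$ consist of the first $n$ coordinates of $x$. If $x'=0$, then the first non-zero coordinate of $xut$ lies in $F^\times$, and so $\|xut\|\ge1$ by the product formula. This contradicts (\ref{short}) for large $q$. Hence $x'\ne0$, and
\[
\|x'g'\|\le\|xut\|\ll q^{-5/16}|\det g'|^{1/n}.
\]
Now (\ref{claim}) follows from (\ref{Hphi}) and (c).

Finally, by (\ref{supp}) the support of $\Phi$ in $G^1$ lies in $U(F)\mathcal K$ for a set $\mathcal K$ with the following property. Each element of $\mathcal K$, and its inverse, has archimedean entries $O(q^{O(1)})$ and becomes integral at all finite places after multiplication by a positive integer $O(q^{O(1)})$. So for $g\in\mathcal K$ there are $O(q^{O(1)})$ elements $\gamma\in G(F)$ with $\gamma g\in\mathcal K$. Also $r_\Omega(g)\ll q^{O(1)}$, since a box of size at most $1$ lies in an $F^\times$-multiple of a fixed compact set. The left hand side of (\ref{keyeq}) is the integral of $r_\Omega(g)\sum_\gamma|\cG_\Phi(\gamma g)|^2$ over $G(F)\backslash G^1$, which has finite volume. By (\ref{claim}) it is $\ll q^{O(1)-2a}\|V\|_j^2$. Taking $a$ large completes the proof.
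\end{proof}

We can now prove Theorem \ref{mean}. Write $A=\Xi A_0$, where $A_0$ is the sum over $\fa$. The polynomial $\Xi_i$ is the Satake transform of a spherical function supported on the integral matrices of determinant $\fb_i$. This set has volume at most $|\fb_i|^{2m}$. The function has $L^2$-norm at most $1$, because the spherical Plancherel measure is a probability measure on the unit torus. Hence its $L^1$-norm is at most $|\fb_i|^m$.

By (a), multiplying a symbol by a Satake transform corresponds to convolving $\Phi_A$ on the right. Therefore
\begin{equation}\label{hecke}
\Phi_A(g)=\sum_\omega c_\omega\Phi_{A_0}(g\omega),\qquad\sum_\omega|c_\omega|\le q^{2m\eta}=q^{1/50}.
\end{equation}
Here each $\omega$ is trivial at $\fq$ and at the finite places of $S$, and both $\omega$ and $\omega^{-1}$ have denominator ideals of norm at most $q^\eta$. We multiply $\omega$ by an element of $\R_+$, of idelic norm between $q^{-\eta}$ and $q^\eta$, so that $\omega\in G^1$. We expand $\Phi_{A'}$ in the same way.

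Let $\Phi=\Phi_{A_0}(\cdot\,\omega)$ and $\Phi'=\Phi_{A_0'}(\cdot\,\omega')$ be two of the resulting terms. Then
\[
\langle\mathcal P_\Phi,\mathcal P_{\Phi'}\rangle=\int_{G(F)\backslash G^1}\sum_{\gamma,\gamma'\in P(F)\backslash G(F)}\cG_\Phi(\gamma g)\overline{\cG_{\Phi'}(\gamma'g)}\,dg.
\]
The terms with $\gamma=\gamma'$ unfold to
\[
\int_{U(F)\backslash G^1}\Phi(g)\overline{\cG_{\Phi'}(g)}\,dg=\langle\Phi,\Phi'\rangle.
\]
Here we used $\int_{U(F)\backslash U(\A)}\cG_{\Phi'}(ug)\psi(u)\,du=\Phi'(g)$. To see this, identify $U(F)\backslash P(F)$ with $U_{m-1}(F)\backslash\GL_{m-1}(F)$. Integration over the last column of $u$ leaves only the cosets in $P_{m-1}(F)$, and repeating the argument column by column leaves only the trivial coset.

Suppose that a term with $\gamma\ne\gamma'$ is non-zero, and put $x=e\gamma-e\gamma'\ne0$. By (\ref{supp}), the vectors $e\gamma g\omega$ and $e\gamma'g\omega'$ are integral outside $S$ and congruent to $e$ modulo $\fq$. At $S$, each lies in $z$ times a fixed compact set, for some $z\in\R_+$ with $|z|\ll X_0^{1/m}$. Thus $xg$ is divisible by $\fq$, and it lies in a box $\Omega$ of size $O(X_0^{1/m}q^{3\eta-1})$ which does not depend on $g$, $\gamma$ or $\gamma'$.

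Consequently each $\gamma$ is paired with at most $r_\Omega(g)$ cosets $\gamma'$, and conversely. By Cauchy's inequality, the off-diagonal terms contribute at most
\[
\left(\int_{P(F)\backslash G^1}|\cG_\Phi|^2r_\Omega\right)^{1/2}\left(\int_{P(F)\backslash G^1}|\cG_{\Phi'}|^2r_\Omega\right)^{1/2}.
\]
The substitution $g\mapsto g\omega^{-1}$ in the first integral replaces $\Phi$ by $\Phi_{A_0}$ and $\Omega$ by $\Omega\omega$. The latter lies in a box of size $O(X_0^{1/m}q^{5\eta-1})$. Since $5\eta<1/(8m)$, Lemma \ref{key} applies, and likewise to the second integral. We obtain
\[
\langle\mathcal P_\Phi,\mathcal P_{\Phi'}\rangle=\langle\Phi,\Phi'\rangle+O\big(q^{-m-1/8}\|V\|_j\|V'\|_j\big).
\]
We sum this over $\omega$ and $\omega'$ using (\ref{hecke}), and apply (\ref{iso}) and (\ref{pars}). Since $1/8-1/25>1/12$, we arrive at (\ref{meaneq}). The last statement of Theorem \ref{mean} is the case $A=A'=1$. It arises from $\Xi=1$, $X=1$ and a function $V$ supported in $[-1/2,1/2]$ with $V(0)=1$. \qed

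\end{document}
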